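# Relaxation of the Ginibre interacting Brownian motion to equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ginibre interacting Brownian motion consists of infinitely many planar Brownian particles with logarithmic repulsion. We prove that it converges to the Ginibre random point field from initial states far from equilibrium. These include the square lattice and its stationary perturbations with finite fourth moment and finite short-range energy. We construct solutions as limits of periodic systems. Given the initial configuration, their law at time $t$ in a disc of radius $R$ differs from equilibrium by at most $CR^2\exp(-t^c)$ in mean total variation. The main tool is a weak logarithmic Sobolev inequality for the periodic Coulomb gas at $\beta=2$ whose constants do not depend on the volume.

**Keywords:** interacting Brownian motions, infinite-dimensional stochastic differential equations, Ginibre random point field, convergence to equilibrium

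## 1. Introduction.

We study the long-time behavior of the infinite-dimensional stochastic differential equation (ISDE)

$$dX^i_t=dB^i_t+\lim_{r\to\infty}\sum_{j\ne i,\ |X^i_t-X^j_t|<r}\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^2}\,dt \tag{1.1}$$

for particles in $\mathbb R^2$. Its equilibrium state is the Ginibre random point field $\mu_{\rm Gin}$, the determinantal field with kernel $\pi^{-1}e^{x\bar y-|x|^2/2-|y|^2/2}$.

Osada [O1, O2] solved (1.1) for $\mu_{\rm Gin}$-almost every initial configuration. Osada and Tanemura [OT] obtained strong solutions and pathwise uniqueness under conditions that include absolute continuity of the law at positive times with respect to $\mu_{\rm Gin}$. H. and S. Osada [OO] extended this theory to Coulomb fields in all dimensions $d\ge2$ and at all temperatures. In each case the equilibrium state is an input to the construction. These results leave open whether the dynamics produces that state from another one.

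Non-equilibrium solutions were constructed by Fritz [Fr] for finite-range potentials, and by Tsai [Ts] and Assiotis–Li [AL] for the Dyson model. Katori and Tanemura [KT] proved that the Dyson model with $\beta=2$ relaxes from $\mathbb Z$ to the sine field. Their proof uses determinantal space-time correlations, which are not available for (1.1).

In the plane, Chafaï [Ch] and Suzuki [Su] recently found the spectral gap of the unlabeled dynamics. A gap controls initial laws with a square-integrable density with respect to equilibrium. For $N$ particles started from a lattice, it gives a relaxation time of order $N$, which says nothing as $N\to\infty$. Logarithmic Sobolev inequalities uniform in $N$ are known when $\beta$ is of order $1/N$ [Ro, GLNW].

We prove that (1.1) relaxes to $\mu_{\rm Gin}$ at a stretched exponential rate (Theorem 3.1). To our knowledge, this is the first such result for the infinite system started from a lattice. The proof has three steps.

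In the first step, we write the Dirichlet form of the periodic system as the kinetic energy of fermions in a magnetic field, as was done in the plane in [Ch]. We then use all the Landau levels rather than only the first gap. A state with Dirichlet energy $I$ turns out to differ from a nearly minimal configuration in about $I$ particles. Its entropy is bounded by $I$ and the Coulomb energy of these misplaced particles.

That energy can be of order $I^2$ if only the number of misplaced particles is known. In the second step, we show that it is of order $I$. We test the Dirichlet form against a vector field built from the misplaced particles. Together the two steps give a weak logarithmic Sobolev inequality, in the sense of [CGG], with volume-independent constants (Theorem 3.3).

In the third step, we deduce the decay of the entropy per particle (Theorem 3.2) and pass to infinite volume.

We borrow several devices. The entropy bound through the Golden–Thompson inequality follows [FL]. The stress tensor and the smearing of charges at the nearest-neighbor distance come from the theory surveyed in [Se]. Lemma 5.2 is a local magnetic version of an inequality of Lieb and Yau [LY], and Section 5.2 is an IMS localization.

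Section 2 fixes notation, and Section 3 states the theorems. Sections 4 and 5 contain the first two steps, and Sections 6 and 7 the third. Section 8 (Appendix) proves an inequality for the Coulomb energy.

## 2. Preliminary: the periodic Coulomb gas and Landau levels.

The letters $C,c$ denote positive absolute constants. Let $N$ be large, $L=\sqrt{\pi N}$ and $\mathbb T=\mathbb R^2/L\mathbb Z^2$. We write $|x|$ for the distance from $0$. Let $g$ be the mean-zero solution of $-\Delta g=2\pi\delta_0-2/N$. By scaling,
$$g(x)=\log(L/|x|)+O(1),\qquad |\nabla^mg(x)|\le C_m|x|^{-m}\quad(m\ge1).$$
Put $K=-\nabla g$, with $K(0)=0$. The components of $K$ are harmonic away from $0$. For $z\in\mathbb T^N$ we set
$$\rho_z=\sum_i\delta_{z_i},\qquad H(z)=\sum_{i<j}g(z_i-z_j),\qquad F_i(z)=\sum_jK(z_i-z_j),$$
$$e(z)=H(z)+\tfrac N2\log L,\qquad r_i=1\wedge\min_{j\ne i}|z_i-z_j|.$$
Let $\mu=\mu_N=\mathcal Z^{-1}e^{-2H}dz$ and $I(f)=\int|\nabla f|^2d\mu$. We use the same letter for a measure on $\mathbb T^N$ and for its Lebesgue density.

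Let $D$ be the set of configurations with distinct points. On $D$ we consider
$$dY^i_t=dB^i_t+F_i(Y_t)\,dt. \tag{2.1}$$
Since $\Delta H=2(N-1)$ on $D$, Itô's formula shows that particles never collide and that, if $Y_0=z$,
$$\mathbb E\,e(Y_t)+\mathbb E\int_0^t\sum_i|F_i(Y_s)|^2ds\le e(z)+Nt. \tag{2.2}$$
Hence $Y$ is the conservative diffusion associated with the closure of $(\frac12I,C_c^\infty(D))$. We denote the domain of this closure by $\mathcal D$.

### 2.1. Smeared charges.

Fix a smooth radial probability density $\zeta$ supported in $B(0,1/2)$. Put $\zeta_s=s^{-2}\zeta(\cdot/s)$, $\chi_s=\zeta_s*\zeta_s$ and $\theta(u)=\int_{|y|>u}\chi_1$. For $s<L/8$, Newton's theorem gives
$$k_s(x):=(K-K*\chi_s)(x)=\theta(|x|/s)\,x/|x|^2 .$$
It also gives, for a radial probability density $b$ supported in $B(0,s)$,
$$2H(z)=\frac1{2\pi}\|K*b*\rho_z\|_2^2+\sum_{i\ne j}\mathfrak s(z_i-z_j)+{\rm const},\qquad 0\le\mathfrak s(x)\le\log_+\frac{2s}{|x|}. \tag{2.3}$$
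For $b=\zeta_1$, the constant is $-N\log L+O(N)$.

Put $E_s=K*\zeta_s*\rho_z$ and $n_s(x)=\rho_z(B(x,2s))$. Since $\zeta_s*\rho_z=1/\pi+\operatorname{div}E_s/2\pi$, we obtain
$$\|E_1\|_2^2+\|n_1\|_2^2\le C(e(z)+CN). \tag{2.4}$$

The discs $B(z_i,r_i/2)$ are disjoint. Suppose that the points $z_i$, $i\in J$, lie in a disc of radius $s$, and that $s\ge1$ or $|J|\ge2$. Then $\sum_Jr_i^2\le Cs^2$, so the Schwarz inequality gives
$$|J|^2\le Cs^2\sum_{i\in J}r_i^{-2}. \tag{2.5}$$
In particular, at most $Cs^2\sum_ir_i^{-2}$ pairs are within distance $s\le1$.

**Lemma 2.1.** Let $1\le s<L/8$ and $z\in\mathbb T^N$. Let $u$ be a Lipschitz vector field and $u^*(x)=\operatorname{ess\,sup}_{B(x,2s)}|\nabla u|$. Then
$$\Big|\sum_iu(z_i)\cdot F_i(z)-\frac1\pi\int u\cdot E_s\Big|\le C\int u^*\,(|E_s|^2+n_s^2).$$

*Proof.* Write $F_i=(\zeta_s*E_s)(z_i)+\sum_jk_s(z_i-z_j)$. Since $k_s$ is odd, the second part contributes $\sum_{i<j}(u(z_i)-u(z_j))\cdot k_s(z_i-z_j)$. This is at most $C\int u^*n_s^2$ in modulus.

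The first part contributes $\int(\zeta_s*\rho_z)\,u\cdot E_s$, up to $C\int u^*n_s|E_s|$. Insert $\zeta_s*\rho_z=1/\pi+\operatorname{div}E_s/2\pi$. A gradient field $E$ satisfies $E\operatorname{div}E=\operatorname{div}(E\otimes E-\frac12|E|^2{\rm Id})$, and an integration by parts concludes the proof. ∎

### 2.2. Landau levels.

We recall some standard facts; see [Fo] for explicit formulas. Let $\mathcal L$ be a holomorphic Hermitian line bundle on $\mathbb T$ of degree $N$ and constant curvature. Its connection $\nabla^{\mathcal L}$ describes a magnetic field of strength $2$. The operator $\mathfrak h=\frac14(-(\nabla^{\mathcal L})^2-2)$ has eigenvalues $0,1,2,\dots$, each of multiplicity $N$.

The kernel $P(x,y)$ of the projection onto $\ker\mathfrak h$, the space of holomorphic sections, is a periodization of the Ginibre kernel. The diamagnetic inequality gives $P(x,x)\le e^{-\beta\mathfrak h}(x,x)\le C/\beta$ for $0<\beta\le1$.

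Let $\psi$ be the normalized Slater determinant of $\ker\mathfrak h$. Then $|\psi|^2=\det G/N!$, where $G=[P(z_i,z_j)]$. As a function of $z_1$, $\psi$ vanishes at $z_2,\dots,z_N$. By Abel's theorem, its last zero is $\alpha-z_2-\dots-z_N$, with $\alpha$ depending only on $\mathcal L$. Thus $\log|\psi|+H+g(\sum z_i-\alpha)$ is harmonic in each variable, and hence constant. This means
$$|\psi|^2=\mu(z)\,p\big(\textstyle\sum z_i-\alpha\big),$$
where $p\le C$ is $e^{-2g}$ divided by its mean.

Translating $\mathcal L$ by $a\in\mathbb T$ changes $\alpha$ by $Na$. We write $\mu^a$ for the resulting determinantal measure $|\psi|^2dz$, and $\langle\cdot\rangle$ for the average over $a$. Then
$$\langle\mu^a\rangle=\mu,\qquad\mu^a\le C\mu. \tag{2.6}$$
As $N\to\infty$, the law of the configuration in a disc of fixed radius under $\mu^a$ converges to that under $\mu_{\rm Gin}$. The convergence is in total variation, uniformly in $a$ and in the center, because the kernels converge uniformly up to gauge.

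Finally, $\mathfrak h_i\psi=0$ implies, for every real Lipschitz function $\varphi$,
$$\int|\nabla_i^{\mathcal L}(\varphi\psi)|^2dz=\int(|\nabla_i\varphi|^2+2\varphi^2)\,|\psi|^2dz. \tag{2.7}$$

## 3. The main theorems: Theorems 3.1–3.3.

### 3.1. Main theorem I: the infinite system.

We label particles by $\mathbb Z^2$ and take initial points $x_j=\sqrt\pi j+\xi_j$. We assume the following.

**(SPL)** The random field $(\xi_j)$ is stationary under $\mathbb Z^2$, and $\mathbb E|\xi_0|^4<\infty$.

**(LOG)** $\mathbb E\sum_{j\ne0}\log_+(1/|x_j-x_0|)<\infty$.

Examples are the lattice itself, independent Gaussian perturbations of it, and the zeros of the Gaussian entire function [ST].

We define the periodic approximation as follows. Let $N=n^2$ and $j\in\{1,\dots,n\}^2$. If $x_j\in[1,L-1]^2$, put $z_j=x_j$. Otherwise call $j$ a *boundary label*, and let $z_j$ be $x_j$ plus an independent uniform point of the unit disc. Solve (2.1) from $z$ modulo $L$. Lift the solution to the plane starting from $z$, and extend it by $Y^{j+nm}=Y^j+Lm$ and $B^{j+nm}=B^j$ for $m\in\mathbb Z^2$. For an independent uniform label $J$, set
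$$X^{N,j}=Y^{J+j}-\sqrt\pi J,\qquad B^{N,j}=B^{J+j}.$$

We sum the drift in (1.1) with the smooth radial cutoff $\theta$:
$$b^j_r(\mathbf X)=\sum_{i\ne j}k_r(X^j-X^i),\qquad k_r(x)=\theta(|x|/r)\,x/|x|^2.$$
This is an average over radii of the partial sums in (1.1), so it has the same limit whenever they converge.

Let $\mathsf X_t=\sum_j\delta_{X^j_t}$. Let $\|\cdot\|_R$ be the total variation distance between laws of configurations restricted to the open disc $B(0,R)$.

**Theorem 3.1.** Assume (SPL) and (LOG). The laws of $(\mathbf X^N,\mathbf B^N)$ are tight in the product of the path spaces. Every limit point $(\mathbf X,\mathbf B)$ has the following properties.

(1) It is a weak solution of (1.1) with $\mathbf X_0$ distributed as $(x_j)$. That is, $\mathbf B$ is a family of independent Brownian motions for the filtration of $(\mathbf X,\mathbf B)$, and
$$X^j_t=X^j_0+B^j_t+\int_0^t\lim_{r\to\infty}b^j_r(\mathbf X_s)\,ds,$$
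where the limit exists in $L^1([0,T]\times\Omega)$ for each $T$. Only finitely many particles visit a bounded set in bounded time.

(2) There are an absolute constant $c>0$ and a constant $C_\xi$ such that, for all $t,R\ge1$,
$$\mathbb E\,\big\|\,\mathbb P(\mathsf X_t\in\cdot\mid\mathbf X_0)-\mu_{\rm Gin}\big\|_R\le C_\xi R^2e^{-t^c}.$$

### 3.2. Main theorems II and III: estimates uniform in the volume.

Let $\nu^z_t$ be the symmetrized law of the solution of (2.1) started at $z$.

**Theorem 3.2.** Let $z\in D$ and $e(z)\le e_0N$ with $e_0\ge0$. Then, for all large $N$ and all $t\ge1$,
$${\rm Ent}(\nu^z_t\,|\,\mu_N)\le C(1+e_0)\big(Ne^{-t^c}+(\log N)^C\big).$$

**Theorem 3.3.** There are absolute constants $\lambda_0,C$ with the following property. If $\lambda_0\le\lambda\le\log N$ and $f\in\mathcal D$ is real and symmetric with $\int f^2d\mu_N=1$, then
$$\int f^2\log f^2\,d\mu_N\le\lambda^C\,(I(f)+1)+Ne^{-\lambda}.$$

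**Remark 3.1.** We do not prove uniqueness for (1.1) from these initial data. Theorem 3.1 concerns all solutions that are limits of the periodic systems. The exponent $c$ is not optimized, and we do not reach the exponential rate suggested by [Ch, Su]. The value $\beta=2$ enters through Section 2.2. The assumptions (SPL) and (LOG) are used only in Section 7.

## 4. Entropy and stable configurations: First step (Proposition 4.1).

In Sections 4 and 5, $f\in C_c^\infty(D)$ is real and symmetric, $\nu=f^2\mu$ is a probability measure, and $I=I(f)$. We take $\lambda_0\le\lambda\le8\log N$, with $\lambda_0$ large.

Let $d(z,y)=\#\{i:z_i\ne y_i\}$, and define
$$Q_\lambda(z)=\min_y\{2H(y)+\lambda d(z,y)\},\qquad W=2H-Q_\lambda,\qquad\kappa=\tfrac2\lambda(Q_\lambda-Q_{\lambda/2}).$$
Any minimizer $y$ for $Q_\lambda(z)$ satisfies $d(z,y)\le\kappa(z)$. It is also *stable*, meaning that moving one particle cannot lower $2H(y)$ by more than $\lambda$. Let $\mathcal G\subset D$ be the set of stable configurations.

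**Proposition 4.1.** We have
$${\rm Ent}(\nu|\mu)\le\lambda I+CNe^{-\lambda}+C+\int W\,d\nu,\qquad\int\kappa\,d\nu\le C(I+Ne^{-\lambda/4}+1).$$

Let $\sigma^a_\beta(z)=\det[e^{-\beta\mathfrak h}(z_i,z_j)]/N!$ for the bundle translated by $a$, and let $\sigma_\beta=\langle\sigma^a_\beta\rangle$.

**Lemma 4.2.** For every $\beta>0$, $\int\log(\nu/\sigma_\beta)\,d\nu\le\beta I/4+C$.

*Proof.* Let $\Psi$ be a bounded symmetric function and $\mathfrak H=\sum_i\mathfrak h_i$. On antisymmetric sections, the Golden–Thompson inequality gives
$$\sup\operatorname{spec}(\Psi-\beta\mathfrak H)\le\log\operatorname{Tr}e^{\Psi-\beta\mathfrak H}\le\log S_a,\qquad S_a=\int e^\Psi\sigma^a_\beta\,dz.$$
Test this on $f\psi$ and use (2.7). With $m_a=\int f^2d\mu^a$, we get
$$\int\Psi f^2d\mu^a\le\frac\beta4\int|\nabla f|^2d\mu^a+m_a\log S_a.$$
By (2.6), $\langle m_a\rangle=1$ and $m_a\log S_a\le m_a\log\langle S_a\rangle+CS_a/\langle S_a\rangle$. Averaging over $a$ gives
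$$\int\Psi\,d\nu\le\beta I/4+\log\int e^\Psi\sigma_\beta\,dz+C.$$
Take $\Psi=\max(\log(\nu/\sigma_\beta),-m)$ and let $m\to\infty$. ∎

*Proof of Proposition 4.1.* Let $\beta=4\lambda$. We have $0\le e^{-\beta\mathfrak h}-P\le e^{1-\beta}e^{-\mathfrak h}$. Hence $[e^{-\beta\mathfrak h}(z_i,z_j)]=G+G'$, where $G'$ is positive semidefinite with diagonal entries at most $Ce^{-\beta}$.

Write $G$ and $G'$ as Gram matrices of vectors $v_i$ and $v_i'$. Expand $\bigwedge_i(v_i\oplus v_i')$ according to the number $k$ of factors $v'_i$. Different values of $k$ give orthogonal terms, so
$$\det(G+G')\le\sum_k\binom Nk\sum_{|A|=k}\det G_{A^c}\det G'_A .$$
By Hadamard's inequality, $\det G'_A\le(Ce^{-\beta})^k$. Since $P$ is a projection of rank $N$,
$$\frac{\langle\det G_{A^c}\rangle}{N!}=\frac1{k!}\int_{\mathbb T^k}\mu(z_{A^c},w)\,dw\le\frac{(\pi Ne^\lambda)^k}{k!}\,\frac{e^{-Q_\lambda(z)}}{\mathcal Z}. \tag{4.1}$$
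Using $\binom Nk\le N^k/k!$ and $\sum_kx^{3k}/k!^3\le e^{3x}$, we obtain $\sigma_\beta\le\exp(CNe^{-\lambda})\,e^{-Q_\lambda}/\mathcal Z$. Lemma 4.2 now yields
$$\int(\log\nu+Q_\lambda+\log\mathcal Z)\,d\nu\le\lambda I+CNe^{-\lambda}+C. \tag{4.2}$$
This is the first claim.

Fischer's inequality gives $\det G\le C^k\det G_{A^c}$. With the equality in (4.1), it follows that
$$\int\sup_w\mu(z_{A^c},w)\,dz\le(CN)^k/k!.$$
Summing over $A$, we get
$$\frac1{\mathcal Z}\int e^{-Q_{\lambda/2}}dz\le\sum_k\binom Nk\frac{(CNe^{-\lambda/2})^k}{k!}\le\exp(CNe^{-\lambda/4}).$$
Jensen's inequality then gives $\int(\log\nu+Q_{\lambda/2}+\log\mathcal Z)\,d\nu\ge-CNe^{-\lambda/4}$. Subtracting this from (4.2) proves the second claim. ∎

From now on $\ell=\lambda^2$.

**Lemma 4.3.** The set $\mathcal G$ is compact. For $y\in\mathcal G$ and $U=g*\rho_y$, the following hold.

(1) Each unit disc contains at most $C\lambda$ points of $y$, and $|\rho_y*\chi_\ell-1/\pi|\le C\lambda/\ell^2$.

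(2) $|\nabla U*\zeta_\ell|\le C$. Moreover $U*\zeta_\ell=u_1+u_2$, with $|u_1|\le C\lambda$ and $|\nabla u_2|\le C\lambda e^{-\lambda}$.

*Proof.* Put $U_i=\sum_{j\ne i}g(y_i-y_j)$. Stability says that
$$\phi_i:=U-g(\cdot-y_i)-U_i+\lambda/2\ge0.$$
Integration over $\mathbb T$ gives $U_i\le\lambda/2$. So $\mathcal G$ stays away from collisions, and it is compact.

Let a bar denote the average over unit discs. Put $\Lambda=\log L-\bar g$, so that $\Lambda(x)=\log(1+|x|)+O(1)$. Since $\phi_j(y_j)=\lambda/2$, $\Delta\phi_j\le2$ and $\phi_j\ge0$, we have $\bar\phi_j\le C\lambda$ on $B(y_j,1)$. We also have
$$\bar\phi_i-\bar\phi_j=\Lambda(\cdot-y_i)-\Lambda(\cdot-y_j)+U_j-U_i.$$
Evaluating at $y_i$ gives $U_j-U_i\le\Lambda(y_i-y_j)+C\lambda$. Hence
$$\bar\phi_i-2\Lambda(\cdot-y_i)\le C\lambda \tag{4.3}$$
within distance $1$ of every particle. Elsewhere the left side has Laplacian $2+2/N>0$. So (4.3) holds on all of $\mathbb T$ by the maximum principle.

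Suppose that an empty disc of radius $s\ge1$ has $y_i$ on its boundary. There $\Delta\phi_i\ge1$, so the mean of $\phi_i$ over the disc is at least $s^2/8$. By (4.3), $s^2\le C\lambda$. Choosing $y_i$ nearest to a given point $x_0$, we conclude that for some constant $\gamma(x_0)$ and all $x$,
$$\int_{B(x,1)}|U-\gamma(x_0)|\le C(\lambda+\log(1+|x-x_0|)).$$
Testing $\rho_y=1/\pi-\Delta U/2\pi$ against bump functions gives (1). Claim (2) follows with $u_2=U*\zeta_{e^\lambda}$, the convolution being taken on $\mathbb R^2$. ∎

## 5. The energy of misplaced particles: Second step (Proposition 5.1).

In this section, $a\lesssim b$ means $a\le\lambda^Cb$.

**Proposition 5.1.** $\int W\,d\nu\lesssim I+Ne^{-\lambda/4}+1$.

Partition $\mathbb T$ into congruent squares with side in $[1/2,1]$. Let $\Gamma$ be the set of their centers. For a square $\square$, let $\square^+$ be its neighborhood of width $8$.

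### 5.1. A Hardy inequality.

**Lemma 5.2.** For every real symmetric Lipschitz function $\varphi$,
$$\int\sum_{i:z_i\in\square}r_i^{-2}\varphi^2\,d\mu\le C\int\sum_{i:z_i\in\square^+}(|\nabla_i\varphi|^2+\varphi^2)\,d\mu.$$
In particular, $\int\sum_ir_i^{-2}d\nu\le C(I+N)$.

*Proof.* Call a pair $\{i,j\}$ *sparse* if $s=|z_i-z_j|<1$ and the disc of radius $2s$ about its midpoint contains at most $100$ particles. A particle belongs to at most $100$ sparse pairs, as one sees by considering the longest of them.

Suppose that $r_i<1$ and that $i$ does not form a sparse pair with a nearest neighbor. By packing, there is $i'$ with $r_{i'}<r_i/2$ and $|z_{i'}-z_i|\le\frac52r_i$. Iterating, we reach $i_*$ that forms a sparse pair with a nearest neighbor, with $r_{i_*}\le r_i$ and $|z_{i_*}-z_i|\le5r_i$. For given $i_*$, boundedly many such $i$ have $r_i$ in any one dyadic interval. Therefore
$$\sum_{z_i\in\square}r_i^{-2}\le\rho_z(\square)+C\sum|z_i-z_j|^{-2},$$
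where the last sum is over sparse pairs with midpoint within distance $6$ of $\square$.

Fix a pair, its midpoint, its length $s$, and all other particles, and rotate the pair about its midpoint. Sparseness is unaffected. Choose a gauge in which the vector potential is bounded near the midpoint. Then $u=\varphi\psi$ changes sign under a half turn. By Wirtinger's inequality, the angular mean of $|u|^2/s^2$ is at most $C$ times that of $|\nabla_i^{\mathcal L}u|^2+|\nabla_j^{\mathcal L}u|^2+|u|^2$.

Integrate and sum over pairs. This bounds the left side of the lemma, with $\mu^a$ in place of $\mu$, by
$$C\sum_i\int1_{\{\operatorname{dist}(z_i,\square)\le7\}}\big(|\nabla^{\mathcal L}_iu|^2+|u|^2\big)\,dz.$$
Now apply (2.7) to $\varphi$ times a Lipschitz cutoff in $z_i$, and average over $a$. ∎

### 5.2. Localization.

The set of misplaced particles depends discontinuously on $z$. We therefore choose it at random.

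A *pattern* $\omega=(A,w)$ consists of $A\subset\{1,\dots,N\}$ and a multiset $w$ of $|A|$ points of $\Gamma$. We call $y\in\mathcal G$ *compatible* with $\omega$ if the points $y_a$, $a\in A$, can be matched to those of $w$ at distances at most $1$. Define
$$e^{-\Phi_\omega(z)}=e^{-\lambda|A|}\max_{y\ {\rm compatible}}\prod_{i\notin A}(1-|z_i-y_i|^2)_+^{2\lambda},\qquad p_\omega=\frac{e^{-\Phi_\omega}}{\sum_{\omega'}e^{-\Phi_{\omega'}}},$$
where an empty maximum is $0$. A minimizer for $Q_\lambda(z)$ provides a pattern with $\Phi_\omega\le\lambda\kappa(z)$. The functions $f_\omega=f\sqrt{p_\omega}$ are Lipschitz.

Write $\mathbf E$ for expectation under $p_\omega(z)\,\nu(dz)$. Put
$$S_\omega=\{z_a:a\in A\}\cup w,\qquad\mathcal N=\{i:\operatorname{dist}(z_i,S_\omega)\le2\ell\},\qquad\mathcal P_\omega=\sum_{i\in\mathcal N}r_i^{-2}.$$
Note that $|A|\le|\mathcal N|\le\mathcal P_\omega$.

**Lemma 5.3.** $\ \mathbf E\Phi_\omega+\sum_\omega I(f_\omega)+\mathbf E\mathcal P_\omega\lesssim I+Ne^{-\lambda/4}+1$.

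*Proof.* We have
$$\sum_\omega e^{-\lambda|A|/2}\le(1+e^{-\lambda/4})^N(1-e^{-\lambda/4})^{-|\Gamma|}\le\exp(CNe^{-\lambda/4}).$$
Hence $\sum_\omega p_\omega e^{\Phi_\omega/2}\le\exp(\lambda\kappa+CNe^{-\lambda/4})$. Jensen's inequality and Proposition 4.1 bound $\mathbf E\Phi_\omega$.

Since $\sum p_\omega=1$,
$$\sum_\omega I(f_\omega)=I+\int\sum_\omega|\nabla\sqrt{p_\omega}|^2d\nu\le I+\tfrac14\mathbf E|\nabla\Phi_\omega|^2.$$
Let $y$ attain the maximum defining $\Phi_\omega$, and let $\delta_i=z_i-y_i$. Almost everywhere on $\{p_\omega>0\}$,
$$|\nabla\Phi_\omega|^2=16\lambda^2\sum_{i\notin A}\frac{|\delta_i|^2}{(1-|\delta_i|^2)^2}.$$
The terms with $|\delta_i|^2\le1/2$ sum to at most $C\lambda\Phi_\omega$.

If $|\delta_i|^2>1/2$, form $\omega'=(A',w')$ by adding $i$ to $A$ and adding to $w$ a grid point nearest to $y_i$. Then
$$(1-|\delta_i|^2)^{-2}p_\omega\le e^\lambda2^{2-2\lambda}p_{\omega'}\le4p_{\omega'}.$$
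The added grid point is within distance $2$ of $z_i$. So each $\omega'$ arises from at most $C|A'|$ pairs $(\omega,i)$, and these terms contribute at most $C\lambda^2\mathbf E|A|$. This bounds $\sum I(f_\omega)$.

For each square, put $\vartheta_{\omega,\square}=1\wedge(3-\operatorname{dist}(\square,S_\omega)/\ell)_+$. The function $\varphi=(\sum_\omega f_\omega^2\vartheta_{\omega,\square}^2)^{1/2}$ is symmetric, because permuting $z$ permutes the patterns. It satisfies $|\nabla_i\varphi|^2\le\sum_\omega|\nabla_i(f_\omega\vartheta_{\omega,\square})|^2$. Applying Lemma 5.2 and summing over the squares, we get
$$\mathbf E\mathcal P_\omega\le C\sum_\omega I(f_\omega)+C\,\mathbf E\,\#\{i:\operatorname{dist}(z_i,S_\omega)\le4\ell\}.$$
When $p_\omega>0$, each $z_i$ with $i\notin A$ is within distance $1$ of $y_i$. By Lemma 4.3 (1), the last count is $\lesssim|A|\le\Phi_\omega$. ∎

### 5.3. The test vector field.

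Fix $\omega$. Let $z^\circ$ consist of $w$ and the points $z_i$, $i\notin A$. Write $\rho^\circ=\rho_{z^\circ}$. Define
$$V=K*\chi_\ell*(\rho_z-\rho^\circ),\qquad q=1\wedge(2-\operatorname{dist}(\cdot,S_\omega)/\ell)_+,\qquad q_i=q(z_i),$$
$$v_i=q_iF_i+(1-q_i)V(z_i),\qquad\mathcal B_\omega=\sum_i\big(\operatorname{div}_iv_i+2v_i\cdot F_i-|v_i|^2\big).$$
Thus $v_i$ is the true force near the misplaced particles, and is their electric field elsewhere.

Integration by parts gives
$$\int f_\omega^2\sum_i(\operatorname{div}_iv_i+2v_i\cdot F_i)\,d\mu=-2\int f_\omega\, v\cdot\nabla f_\omega\,d\mu.$$
Hence
$$\mathbf E\mathcal B_\omega\le\sum_\omega I(f_\omega). \tag{5.1}$$

**Lemma 5.4.** Let $\mathcal R=\mathcal P_\omega+\Phi_\omega+Ne^{-\lambda}$. For almost every $z$ with $p_\omega(z)>0$,
$$W\le C\mathcal B_\omega+\lambda^C(\mathcal R+\kappa)+Ce^{-2\lambda}\sum_ir_i^{-2}.$$

*Proof.* We first collect bounds on the fields, and then argue in three steps.

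**Bounds on the fields.** The configuration $z^\circ$ is obtained from some $y\in\mathcal G$ by displacements with $|\delta_j|\le1$ and $\sum|\delta_j|^2\le\Phi_\omega$. These change $\rho_y*\chi_\ell$ by at most $C\lambda/\ell$. By Lemma 4.3,
$$\rho^\circ(B(x,1))\lesssim1,\qquad|\rho^\circ*\chi_\ell-1/\pi|\le1/20. \tag{5.2}$$

Put $E=K*\zeta_\ell*\rho^\circ=E_y+E_\delta$, where $E_y=-\nabla(u_1+u_2)$ is the bounded field in Lemma 4.3 (2). Then $E_\delta=-K*\operatorname{div}\Pi$, where
$$\Pi=\sum_j\delta_j\int_0^1\zeta_\ell(\cdot-y_j-s\delta_j)\,ds,\qquad\|\Pi\|_\infty\lesssim1,\qquad\|\Pi\|_2^2\lesssim\Phi_\omega.$$
Riesz transforms are bounded on $L^2$ and $L^4$, so
$$\|E_\delta\|_2^2+\|E_\delta\|_4^4\lesssim\mathcal R. \tag{5.3}$$

Let $n_{\mathcal N}(x)$ count the $i\in\mathcal N$ with $|z_i-x|\le2\ell$. By (2.5), $\|n_{\mathcal N}\|_2^2\lesssim\mathcal P_\omega$. Therefore
$$\sum_{i\in\mathcal N}\sup_{B(z_i,1)}|\zeta_\ell*E|^2\lesssim|\mathcal N|+\int n_{\mathcal N}|E_\delta|^2\lesssim\mathcal R. \tag{5.4}$$

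Put $m=\zeta_\ell*(\rho_z-\rho^\circ)$. Then $\|m\|_1+\|m\|_2^2\lesssim\mathcal P_\omega$. We use the Calderón–Zygmund bound $\|\nabla K*m\|_p\le C(p-1)^{-1}\|m\|_p$ for $1<p\le2$. Taking $p=1+1/\lambda$ and using the Hölder and Young inequalities, we get
$$\|\nabla K*m\|_1\lesssim N^{\frac1{\lambda+1}}\mathcal P_\omega^{\frac\lambda{\lambda+1}}\le Ne^{-\lambda}+3\mathcal P_\omega.$$
The function $V^*(x)=\sup_{B(x,2\ell)}|\nabla V|$ is at most $C$ times the mean of $|\nabla K*m|$ over $B(x,3\ell)$. Using also $p=2$ and (5.2), we obtain
$$\|V^*\|_1+\|V^*\|_2^2+\sum_{i\notin A}V^*(z_i)^2\lesssim\mathcal R. \tag{5.5}$$

**Step I.** Let $\mathcal J=\sum_i\big(q_i|F_i|^2+(1-q_i)|V(z_i)|^2\big)$. We claim that, for $0<\varepsilon<1$,
$$\mathcal J\le\mathcal B_\omega+\varepsilon\|V\|_2^2+\varepsilon^{-1}\lambda^C\mathcal R. \tag{5.6}$$

For $a\in A$ we have $v_a=F_a$. If $q_i<1$, then $i\notin A$ and $z_i$ is farther than $\ell$ from $S_\omega$. In that case
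$$F_i(z)=V(z_i)+F_i(z^\circ),\qquad\operatorname{div}V(z_i)=0.$$
It follows that $\operatorname{div}_iv_i\ge-2q_i-|\nabla q(z_i)||F_i(z^\circ)|$, where the last term occurs only for $i\in\mathcal N$ with $q_i<1$. For such $i$, (5.2) gives $|F_i(z^\circ)|\lesssim|\zeta_\ell*E(z_i)|+1/r_i$. By (5.4), $\sum_i\operatorname{div}_iv_i\ge-\lambda^C\mathcal R$.

By convexity, $|v_i|^2\le q_i|F_i|^2+(1-q_i)|V(z_i)|^2$. The field $u=(1-q)V$ vanishes on $S_\omega$, so
$$\sum_i(2v_i\cdot F_i-|v_i|^2)\ge\mathcal J+2\sum_iu(z_i^\circ)\cdot F_i(z^\circ).$$
We estimate the last sum by Lemma 2.1, applied to $z^\circ$ with $s=\ell$.

Let $\mathcal O=\{\operatorname{dist}(\cdot,S_\omega)\le4\ell\}$, which has area $\lesssim|A|$. We have $u^*\le C(V^*+|V|1_{\mathcal O})$. By (5.2), the error term in Lemma 2.1 is
$$\lesssim\int(V^*+|V|1_{\mathcal O})(1+|E_\delta|^2)\lesssim\mathcal R+\|V\|_2\mathcal R^{1/2},$$
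where we used (5.3) and (5.5). The main term is $\pi^{-1}$ times
$$\int u\cdot E=\int u_1\operatorname{div}V-\int V\cdot\nabla u_2-\int qV\cdot E_y+\int u\cdot E_\delta.$$
Since $\|\operatorname{div}V\|_1\le C|A|$ and $\|\nabla u_2\|_2^2\lesssim Ne^{-2\lambda}$, it obeys the same bound. This proves (5.6).

**Step II.** We claim that
$$\|V\|_2^2\le C\mathcal J+\lambda^C\mathcal R. \tag{5.7}$$

Put $\eta_i=r_i/4$ and
$$\rho'=\sum_i\big(q_i\chi_{\eta_i}+(1-q_i)\chi_\ell\big)(\cdot-z_i)+\Big(\frac1\pi+\frac1{20}-\rho^\circ*\chi_\ell\Big),\qquad V'=K*\rho'.$$
By (5.2), the last bracket lies in $[0,1/10]$. So $\rho'\ge0$, and its mean is $1/\pi+1/20$. Proposition 8.1 gives $\int\rho'|V'|^2\ge\frac12(\frac1\pi+\frac1{20})\|V'\|_2^2$. Subtracting the contribution of the bracket, we get
$$\frac1{20}\|V'\|_2^2\le\sum_i\int\big(q_i\chi_{\eta_i}+(1-q_i)\chi_\ell\big)(x-z_i)\,|V'(x)|^2dx. \tag{5.8}$$

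The discs $B(z_i,\eta_i)$ are disjoint, so $\|\sum_iq_i\chi_{\eta_i}(\cdot-z_i)\|_2^2\le C\mathcal P_\omega$. We have
$$V'-V=\sum_iq_i(k_\ell-k_{\eta_i})(\cdot-z_i),\qquad|k_\ell-k_\eta|\le C\big(|\cdot|^{-1}1_{B(0,2\ell)}\big)*\chi_\eta.$$
Young's inequality and the identity $\|\nabla V'\|_2=\|\operatorname{div}V'\|_2$ give
$$\|V'-V\|_2^2+\|\nabla V'\|_2^2\lesssim\mathcal P_\omega. \tag{5.9}$$
By (5.2), (5.5) and (5.9), the terms with $\chi_\ell$ in (5.8) sum to at most $C\sum(1-q_i)|V(z_i)|^2+\lambda^C\mathcal R$.

For the terms with $\chi_{\eta_i}$, Poincaré's inequality bounds the variance of $V'$ under $\chi_{\eta_i}(\cdot-z_i)$ by $C\int_{B(z_i,\eta_i)}|\nabla V'|^2$. These variances sum to $\lesssim\mathcal P_\omega$. To find the mean, write
$$V'=\sum_j(K*\chi_{\eta_j})(\cdot-z_j)-\zeta_\ell*E-\sum_j(1-q_j)(k_\ell-k_{\eta_j})(\cdot-z_j).$$
The first sum has mean exactly $F_i$, by harmonicity and oddness of $K$. The second term is controlled by (5.4). The last sum involves only $j\notin A$, so it is $\lesssim1/r_i$ on $B(z_i,\eta_i)$. The terms with $\chi_{\eta_i}$ thus sum to at most $C\sum q_i|F_i|^2+\lambda^C\mathcal R$. This proves (5.7).

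Combining (5.6) and (5.7) with a small absolute $\varepsilon$, we obtain
$$\|V\|_2^2\le C\mathcal B_\omega+\lambda^C\mathcal R. \tag{5.10}$$

**Step III.** Let $y^*$ be a minimizer for $Q_\lambda(z)$, so that $W\le2H(z)-2H(y^*)$. We use (2.3) with $b=\chi_\ell$.

Put $E_*=K*\chi_\ell*(\rho_z-\rho_{y^*})$. Then $\|\operatorname{div}E_*\|_1\le C\kappa$. The field of $z$ is $V+\zeta_\ell*E$, so the difference of the squared norms in (2.3) equals
$$2\int E_*\cdot(V+\zeta_\ell*E)-\|E_*\|_2^2\le C\lambda\kappa+\|V+\zeta_\ell*(E_\delta-\nabla u_2)\|_2^2.$$
Here we integrated the term with $u_1$ by parts and completed the square. The right side is at most $2\|V\|_2^2+\lambda^C(\mathcal R+\kappa)$.

In the short-range part, only pairs containing one of the at most $\kappa$ indices with $z_i\ne y_i^*$ contribute. We have
$$\mathfrak s(x)\le C\lambda1_{\{|x|<2\ell\}}+\log_+(e^{-\lambda}/|x|).$$
Among contributing pairs within distance $2\ell$, those disjoint from $A$ number $\lesssim\kappa$ by (5.2). The others lie in $\mathcal N$ and number $\lesssim\mathcal P_\omega$. By (2.5), the logarithms sum over all pairs to at most $Ce^{-2\lambda}\sum r_i^{-2}$. With (5.10), the lemma follows. ∎

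*Proof of Proposition 5.1.* Take the expectation $\mathbf E$ in Lemma 5.4. Then apply (5.1), Lemma 5.3, Proposition 4.1 and Lemma 5.2. ∎

## 6. Proof of Theorems 3.2–3.3.

*Proof of Theorem 3.3.* Propositions 4.1 and 5.1 give ${\rm Ent}(\nu|\mu)\le\lambda^C(I+Ne^{-\lambda/4}+1)$. Replace $\lambda$ by $8\lambda$ and enlarge $C$ and $\lambda_0$. The inequality extends from $C_c^\infty(D)$ to $\mathcal D$ by Fatou's lemma. ∎

*Proof of Theorem 3.2.* By Hadamard's inequality, $\sigma_\beta\le(C/\beta)^N/N!$ for $\beta\le1$. By (2.4), $\log\mathcal Z\le3N\log L+CN$. Lemma 4.2 with $\beta=N/(N+I)$ therefore gives
$${\rm Ent}(\nu|\mu)\le CN+N\log(1+I/N)+2\int e\,d\nu. \tag{6.1}$$
By Lemma 5.2, this extends to symmetric $f\in\mathcal D$.

First take a symmetric initial law whose density with respect to $\mu$ is bounded above and below, and whose mean energy is at most $e_0N+1$. Let $\nu_t$ be the law at time $t$. Put $h(t)={\rm Ent}(\nu_t|\mu)/N$ and $I_t=I(\sqrt{d\nu_t/d\mu})$, so that $h'=-2I_t/N$.

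By (2.2) and (6.1), for $t\le1$ we have $h'\le-h^2/4$ whenever $h\ge C(1+e_0)$. Hence
$$h(t)\le C(1+e_0)+4/t\qquad(0<t\le1).$$
With Lemma 5.2, this also gives, for $0<\delta<1\le T$,
$$\int_\delta^T\!\!\int\sum_ir_i^{-2}\,d\nu_t\,dt\le CN(e_0+T+1/\delta). \tag{6.2}$$

Theorem 3.3 gives $h'\le-2\lambda^{-C}(h-e^{-\lambda})+2/N$. Therefore
$$h(t)\le h(1)\,e^{-2(t-1)/\lambda^C}+e^{-\lambda}+\lambda^C/N.$$
Take $\lambda=t^{1/(C+1)}$ when this lies in $[\lambda_0,\log N]$, and use the monotonicity of $h$ for other times. This is the claimed bound.

Finally, let the initial law converge weakly to the symmetrized point mass at $z$. Solutions of (2.1) depend continuously on the initial point. The bound and (6.2) pass to the limit by lower semicontinuity. ∎

## 7. The Ginibre interacting Brownian motion: proof of Theorem 3.1.

Constants in this section may depend on the law of $\xi$ and on $T$. We write $E_r(t)=K*\zeta_r*\rho_{Y_t}$.

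### 7.1. The initial energy and the far field.

**Lemma 7.1.** We have $\mathbb E\,e(z)\le CN$ and $\lim_{r\to\infty}\limsup_NN^{-1}\mathbb E\|E_r(0)\|_2^2=0$.

*Proof.* Let $d_j$ be the shortest displacement on $\mathbb T$ from $\sqrt\pi j$ to $z_j$. Put $R_j=|\xi_j|+2$ and
$$\Pi_j^r=d_j\int_0^1\zeta_r(\cdot-\sqrt\pi j-sd_j)\,ds.$$
Then $E_r(0)$ is the sum of $-K*\operatorname{div}\sum_j\Pi^r_j$ and the smeared field of the lattice. The latter is $O(1/r)$ for $r\ge1$. The operator $K*\operatorname{div}$ is bounded on $L^2$ and annihilates constants.

We have $|\Pi_j^1|\le C1_{B(\sqrt\pi j,R_j)}$. Assign each intersecting pair of these discs to the larger one. This gives, for any set $M$ of labels,
$$\Big\|\sum_{j\in M}|\Pi_j^r|\Big\|_2^2\le C\sum_{j\in M}R_j^4 \tag{7.1}$$
when $r=1$. The case $r>1$ follows from $\zeta_r\le C(r^{-2}1_{B(0,r)})*\zeta_1$.

Thus the field term in (2.3), with $b=\zeta_1$, has mean at most $CN$. Short-range terms without a boundary label are bounded by (LOG). Each remaining term has bounded mean over the added uniform points, and vanishes unless $x_i$ and $x_j$ are within distance $3$ on $\mathbb T$. There are at most $C\sum R_j^2$ such pairs. This proves the first claim.

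Fix $m\ge1$. By (7.1), the boundary labels and the labels with $|\xi_j|>m$ contribute at most $CN\,\mathbb E[R_0^4;|\xi_0|>m]+o(N)$ to $\mathbb E\|E_r(0)\|_2^2$. Outside a region of area $o(N)$, the other $\Pi_j^r$ sum to
$$\sum_{j\in\mathbb Z^2}\xi_j1_{\{|\xi_j|\le m\}}\zeta_r(x-\sqrt\pi j)+O(m^2/r)$$
for $r\ge m$. Inside that region their sum is $O(m)$. By the mean ergodic theorem, the displayed sum converges in $L^2(\Omega)$ as $r\to\infty$, uniformly in $x$, to a random vector independent of $x$. Let $N$, $r$ and $m$ tend to infinity in this order. ∎

**Lemma 7.2.** $\displaystyle\lim_{r\to\infty}\limsup_N\sup_{t\le T}\frac1N\,\mathbb E\sum_j\big|F_j(Y_t)-b_r^j(Y_t)\big|=0$.

*Proof.* By (2.2), (2.4) and Lemma 7.1,
$$\mathbb E\big(\|E_1(t)\|_2^2+\|n_1(t)\|_2^2\big)\le CN\qquad(t\le T). \tag{7.2}$$

Fix $x$, and let $\varphi$ be a component of $(K*\zeta_r)(x-\cdot)$. Then $\int\varphi=0$ and $|\nabla^m\varphi(y)|\le C(r+|x-y|)^{-1-m}$ for $m=1,2$. Apply Itô's formula to $\sum_j\varphi(Y_t^j)$, and Lemma 2.1 with $u=\nabla\varphi$ and $s=1$. The main term of the drift is
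$$\frac1\pi\int\nabla\varphi\cdot E_1=-2\sum_j(\varphi*\zeta_1)(Y^j_t).$$
Replacing $\varphi*\zeta_1$ by $\varphi$ costs only second derivatives of $\varphi$, since $\zeta_1$ is even. Hence
$$dE_r(t,x)=-2E_r(t,x)\,dt+\epsilon(t,x)\,dt+dM_t(x),$$
where $M(x)$ is a martingale and
$$|\epsilon(t,x)|\le C\int(r+|x-y|)^{-3}\big(|E_1|^2+n_1^2\big)(t,y)\,dy.$$
By (7.2), $\mathbb E\|\epsilon(t)\|_1\le CN/r$. Also $\int\mathbb E\langle M(x)\rangle_T\,dx\le CN/r^2$. Variation of constants yields
$$\mathbb E\|E_r(t)\|_1\le\mathbb E\|E_r(0)\|_1+CN/r.$$

Now $F_j-b^j_r=(\zeta_r*E_r)(Y^j)$, and so
$$\sum_j|F_j-b_r^j|\le\int(\zeta_r*\rho_Y)|E_r|\le\|E_r\|_1+\|\operatorname{div}E_r\|_2\|E_r\|_2.$$
Writing $E_r=\zeta_r*E_1+\zeta_r*(K-K*\zeta_1)*\rho_Y$, we see that
$$\|E_r\|_2+r\|\operatorname{div}E_r\|_2\le C(\|E_1\|_2+\|n_1\|_2).$$
The claim follows from (7.2) and Lemma 7.1. ∎

### 7.2. Completion of the proof.

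*Proof of Theorem 3.1 (1).* The displacements $X^{N,j}-\sqrt\pi j$ form a stationary field, and $\mathbf X_0^N$ converges in law to $(x_j)$. By (2.2) and Lemma 7.1, each drift is bounded in $L^2([0,T]\times\Omega)$ uniformly in $N$. This gives tightness.

In any limit, the $B^j$ are independent Brownian motions whose increments are independent of the past of $(\mathbf X,\mathbf B)$. Moreover
$$X^j=X_0^j+B^j+\int_0^\cdot b^j_s\,ds,\qquad b^j\in L^2([0,T]\times\Omega).$$
The supremum of the displacement over $[0,T]$ has a finite second moment. Stationarity and the Borel–Cantelli lemma then show that only finitely many particles visit a bounded set before time $T$.

It remains to identify $b^0$. We approximate $b_r^0$ by the bounded continuous function $\sum_{0<|i|\le m}(k_r-k_\eta)(X^0-X^i)$. By (2.5) and (6.2),
$$\mathbb E\int_\delta^T\sum_{i\ne0}|k_\eta(X^{N,0}_t-X^{N,i}_t)|\,dt\le C_\delta\eta.$$
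By stationarity, for $1\le R\le m$ and $t\le T$,
$$\mathbb E\,\#\{i:|i|>m,\ |X_t^{N,i}|\le R\}\le CR^2\,\mathbb P(|X_t^{N,0}|>m/2)\le CR^2/m^2. \tag{7.3}$$
Both bounds are uniform in $N$ and persist in the limit. Since $X^{N,0}$ is tight, it follows that $\int_\delta^\cdot b_r^0(\mathbf X^N_s)\,ds$ converges in law jointly with $(\mathbf X^N,\mathbf B^N)$.

The variation of a path is lower semicontinuous. Lemma 7.2 therefore gives
$$\mathbb E\int_\delta^T|b^0_s-b_r^0(\mathbf X_s)|\,ds\le\varepsilon(r),$$
where $\varepsilon(r)\to0$ does not depend on $\delta$. Let $\delta\to0$. By stationarity, this proves (1) for every label. ∎

*Proof of Theorem 3.1 (2).* We use the concentration inequality of Pemantle and Peres [PP]. Consider a determinantal process of $N$ points, and a function $\Psi$ that changes by at most $1$ when a point is added or removed. Then $\mathbb P(|\Psi-\mathbb E\Psi|\ge u)\le Ce^{-u^2/(CN)}$. Consequently $\log\mathbb Ee^{s(\Psi-\mathbb E\Psi)}\le Cs^2N$.

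Fix $z$. For each of the $N$ labels $j$, let $\tau_j$ be the total variation distance between $\nu_t^z$ and $\mu_{\rm Gin}$ in $B(\sqrt\pi j,R)$. Choose an event in this disc on which $\nu^z_t$ exceeds $\mu_{\rm Gin}$ by $\tau_j$. Let $\Psi$ be the sum of the indicators of these events. One point changes $\Psi$ by at most $CR^2$.

Apply the concentration bound to each $\mu^a$, and use (2.6) and the entropy inequality. This gives
$$\int\Psi\,d\nu_t^z-\sup_a\int\Psi\,d\mu^a\le CR^2\sqrt{N\,{\rm Ent}(\nu_t^z|\mu)}.$$
By the local convergence of $\mu^a$ in Section 2.2, Theorem 3.2 and Lemma 7.1,
$$\frac1N\,\mathbb E\sum_j\tau_j\le CR^2e^{-t^c/2}+o(1)\qquad(N\to\infty). \tag{7.4}$$

Consider the joint law of $\mathbf X_0^N$ and the restriction of $\mathsf X_t^N$ to $B(0,R)$. By convexity, (7.4) bounds its total variation distance from the product of the law of $\mathbf X_0^N$ and the restricted Ginibre law. Both laws converge weakly along the subsequence, by (7.3). Total variation is lower semicontinuous, so (2) follows after decreasing $c$. ∎

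## 8. Appendix: an inequality for the Coulomb energy.

**Proposition 8.1.** Let $\rho\ge0$ be a smooth function on $\mathbb T$ with mean $\bar\rho$, and let $V=K*\rho$. Then $\int\rho|V|^2\ge\frac12\bar\rho\int|V|^2$.

*Proof.* Write $\rho=\bar\rho(1+\Delta\phi_1)$, so that $V=2\pi\bar\rho\nabla\phi_1$. We must prove $\mathcal F(\phi_1)\ge0$, where
$$\mathcal F(\phi)=\int\Big(\frac12+\Delta\phi\Big)|\nabla\phi|^2.$$
By approximation, we may assume $1+\Delta\phi_1>0$.

We use Theorem 1.1 of Chen and He [CH]. On a compact Riemannian manifold, any two smooth functions with $1+\Delta\phi>0$ are joined by a smooth path of such functions solving
$$(1+\Delta\phi)\ddot\phi-|\nabla\dot\phi|^2=1.$$
Take such a path from $0$ to $\phi_1$. Put $s=\Delta\phi$, $\varrho=1+s$, $M=\nabla^2\phi$ and $v=\nabla\dot\phi$. In two dimensions, integration by parts gives
$$\frac{d\mathcal F}{dt}=-\int\dot\phi\,(s+4\det M).$$
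The cofactor matrix of $M$ is divergence free. Hence
$$\frac{d^2\mathcal F}{dt^2}=\int\Big(-\ddot\phi\,(s+4\det M)+|v|^2+4\,v\cdot(\operatorname{cof}M)v\Big).$$

Let $s/2\pm\gamma$, with $\gamma\ge0$, be the eigenvalues of $M$. They are also those of $\operatorname{cof}M$, and $s+4\det M=s\varrho-4\gamma^2$. Inserting $\ddot\phi=(|v|^2+1)/\varrho$ and $\int s=0$, we obtain
$$\frac{d^2\mathcal F}{dt^2}\ge\int\frac{|v|^2(2\gamma-\varrho)^2+4\gamma^2}{\varrho}\ge0.$$
Both $\mathcal F$ and its derivative vanish at $t=0$. Therefore $\mathcal F(\phi_1)\ge0$. ∎
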